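\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\lr}{\leftrightarrow}

\begin{document}
\title{Excursion decompositions of the continuum GFF in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

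\begin{abstract}
We determine when the continuum Gaussian free field (GFF) is a Markovian sum of positive and negative excursions, and when this sum is unique. On an arbitrary bounded open subset of $\R^d$, $d\ge2$, an excursion decomposition exists if and only if $d\le5$, and it is unique if and only if $d=2$. This extends the theorem of Aru, Lupu and Sep\'ulveda for simply connected planar domains. The non-uniqueness answers a question of Werner: in dimensions $3$, $4$ and $5$, the scaling limit of the sign clusters of the metric graph GFF is not determined by the limiting field.
\end{abstract}

\maketitle

\section{Introduction}

A Brownian path is the sum of its excursions away from zero, and these can be read off from the path. The Gaussian free field (GFF) is the analogue of Brownian motion with $d$-dimensional time, but for $d\geq2$ it is too rough to have a sign. Aru, Lupu and Sep\'ulveda \cite{ALS} nevertheless showed that in a bounded simply connected planar domain it is a sum of positive and negative measures with disjoint connected supports, and that a Markov property singles out this decomposition.

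Their proof uses level lines and CLE$_4$, so it is tied to the plane. Werner \cite{Wer} conjectured that the sign clusters of the metric graph GFF also have a scaling limit for $d=3,4,5$, and asked whether this limit is determined by the continuum field. He predicted that there is no decomposition for $d>6$, and left $d=6$ aside. Cai and Ding \cite{CD26} have recently proved that the clusters converge as sets for $d=3,4,5$. Here we settle the existence and the uniqueness of the decomposition of the field, in every dimension and every bounded domain.

Throughout, $d\ge2$ and $D\subset\R^d$ is a non-empty bounded open set, with no assumption on its topology or its boundary. We let $\Phi$ be the zero boundary GFF in $D$, viewed as a distribution on $\R^d$. Its covariance is the Green's function $G_D$ of $-\Delta$.

\begin{defn}[Excursion decomposition]\label{d:exc}
Consider a random countable collection $(C_k,\sigma_k,\nu_k)_{k\ge1}$, defined on the probability space of $\Phi$ or on an extension of it. Here $\nu_k$ is a non-zero finite positive measure on $D$, the cluster $C_k\subseteq\overline D$ is its support, and $\sigma_k=\pm1$. The collection is an excursion decomposition of $\Phi$ if the following hold.
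\begin{enumerate}
\item $\Phi=\sum_k\sigma_k\nu_k$.
\item For every relatively closed $K\subseteq D$, set
\[
K^{exc}=K\cup\bigcup_{k:\,C_k\cap K\ne\emptyset}C_k,\qquad \Phi_K=\sum_{k:\,C_k\cap K\neq\emptyset}\sigma_k\nu_k .
\]
Conditionally on the excursions that meet $K$, the field $\Phi-\Phi_K$ is a zero boundary GFF in $D\setminus K^{exc}$.
\item Each $C_k$ is connected and has positive diameter. For each $\eps>0$, only finitely many have diameter above $\eps$. Finally, $\nu_j(C_k)=0$ for $j\ne k$.
\end{enumerate}
The sums are ordered by decreasing diameter, and must converge in probability against each test function.
\end{defn}

Our results come in three theorems. The first is the main one.

\begin{thm}[Existence and uniqueness]\label{t:main}
\leavevmode
\begin{enumerate}
\item If $d=2$, then $\Phi$ has exactly one excursion decomposition. It is a measurable function of $\Phi$, and its clusters are pairwise disjoint.
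\item If $d\in\{3,4,5\}$, then $\Phi$ has an excursion decomposition, but it is not unique: there are two decompositions of the same field that differ with positive probability.
\item If $d\ge6$, then $\Phi$ has no excursion decomposition.
\end{enumerate}
\end{thm}

The decompositions that we construct have the following further properties.

\begin{thm}[Properties]\label{t:prop}
Let $2\le d\le5$. The signs are i.i.d., symmetric, and independent of $(C_k,\nu_k)_k$, and $\E\sum_k\nu_k(dx)\nu_k(dy)=G_D(x,y)\,dx\,dy$. The sums in Definition \ref{d:exc} converge a.s.\ in every separable Banach space of distributions that a.s.\ contains $\Phi$. In particular they converge in $H^s(\R^d)$ for all $s<1-d/2$, which is the optimal range.
\end{thm}

They are limits of the sign clusters of the metric graph GFF, defined in Section \ref{s:prelim}.

\begin{thm}[Limits from the metric graph]\label{t:conv}
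Let $2\le d\le5$. The metric graph GFF, together with its sign clusters, their signs and their measures, is tight as the mesh tends to $0$. In any subsequential limit, the non-zero measures and their signs form an excursion decomposition of the limiting field $\Phi$. If $d\in\{3,4,5\}$, then neither this decomposition nor the family of limiting sets is a measurable function of $\Phi$.
\end{thm}

We add some remarks on these statements and on earlier work.

\begin{enumerate}[i.]
\item In \cite{ALS} the Markov property is stated for paths issued from the boundary, the clusters are required to be disjoint, and the sum converges in $H^{-1-\eps}$. The extensions to multiply connected domains and to $H^{-\eps}$ are anticipated there. For simply connected planar domains, related expansions in $H^{-\eps}$ appear in \cite{JLQ,Lup25}. Our uniqueness proof needs the Markov property only for dyadic squares or, if the clusters are disjoint, only for segments issued from the boundary (Proposition \ref{p:uniq}).

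\item We ask for $\nu_j(C_k)=0$ rather than disjointness because for $d=3,4,5$ the limiting clusters touch. This comes out of Section \ref{s:nonuniq}, and agrees with the results on pivotal edges in \cite{CD25}.

\item For $d=3,4,5$ the closest works are \cite{CD26,DPR}. The first proves convergence and conformal invariance of the clusters as sets, and shows that the limit is not determined by the \emph{Brownian loop soup}. The second shows that the limiting clusters have positive capacity and dimension $1+d/2$. We use neither. What we add is the decomposition of the field, its Markov property, and non-measurability with respect to the \emph{field}, which is the question in \cite[Section 4]{Wer}.

\item Part (3) of Theorem \ref{t:main} includes the critical dimension $6$, and concerns all decompositions, not only lattice limits. Its proof refines the comparison between the size and the mass of a local set in \cite{Sep}. A work on the non-existence of level sets in higher dimensions is announced in \cite{AS}; we have not seen it.

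\item Our only percolation input is the crossing bound of Theorem \ref{t:cross}. The exploration martingales and the capacity estimate that we use go back to \cite{LW,DW}, and bounds in the spirit of \eqref{e:hit} appear in \cite{CD24b}. Comparing conditionally independent local sets is an idea of \cite{SS}. Ruling out the merging of clusters through correlations of signs is an idea of \cite{ALS}.
\end{enumerate}

Section \ref{s:prelim} contains the preliminaries. Section \ref{s:exist} constructs the decomposition and proves Theorem \ref{t:prop}. Uniqueness in the plane is proved in Section \ref{s:uniq}, non-uniqueness in Section \ref{s:nonuniq}, and non-existence in Section \ref{s:high}, where we also say what is left open.

\section{Definitions and preliminaries}\label{s:prelim}

We write $a\lesssim b$ if $a\le cb$ for a constant $c$ that depends neither on the mesh nor on the killing introduced below.

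\subsection{Local sets}
For closed $A$, the space $H^1_0(D\setminus A)$ consists of the functions of $H^1_0(D)$ that vanish quasi-everywhere (q.e.) on $A$ \cite[Theorem 9.1.3]{AH}. For open $W\subseteq D$, let $P_W$ be the orthogonal projection onto $H^1_0(W)$. Then $P_W\Phi$ is a GFF in $W$, independent of $\Phi-P_W\Phi$.

\begin{defn}[Local set]
Let the closed set $A$ and the distribution $\Phi_A$ be measurable with respect to a $\sigma$-field $\F$. We call $A$ a local set if, conditionally on $\F$, the field $\Phi^A=\Phi-\Phi_A$ is a GFF in $D\setminus A$. It has zero boundary values if $\Phi_A$ is supported in $A$.
\end{defn}

Let $\chi_m$ be smooth functions, determined by $A$, that equal $1$ near $A$ and decrease to $\1_A$. Computing the conditional variance gives
\begin{equation}\label{e:cutoff}
(\Phi^A,f\chi_m)\to0\quad\text{in probability}
\end{equation}
for every test function $f$. So if $A$ has zero boundary values, then $(\Phi^A,f)=\lim_m(\Phi,f(1-\chi_m))$, and $\Phi_A$ is a function of $(\Phi,A)$.

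\subsection{The metric graph GFF}
We work on $n^{-1}\Z^d$, with $n$ a power of two if $d=2$. Set
\[
\langle f,g\rangle=n^{-d}\sum_xf(x)g(x),\qquad Lf(x)=n^2\sum_{y\sim x}(f(x)-f(y)).
\]
Let $D_n$ be the set of vertices $x$ with $x+[-2/n,2/n]^d\subset D$. A \emph{killing} is a function $V$ with values in $[0,\infty]$ that is infinite off $D_n$. The operator $L+V$ acts on functions that vanish where $V=\infty$. We write $G_V$ for its inverse and for the kernel of the inverse, and put $\En_V(v)=\langle v,(L+V)v\rangle$. The total killing rate is $\kappa=(L+V)1\geq0$, so that $G_V\kappa=1$ on $\{V<\infty\}$. If $(L+V)u=0$ on the support of $\chi$, summation by parts gives
\begin{equation}\label{e:cacc}
\En_V(\chi u)=n^{2-d}\sum_{\{x,y\}:\,x\sim y}u(x)u(y)(\chi(x)-\chi(y))^2 .
\end{equation}

Under $\P_V$, the field $\phi$ is centred Gaussian with covariance $G_V$, and it is extended to the edges by independent Brownian bridges. An edge is open if the field does not vanish on it. Given the values at the vertices, edges are open independently, with probabilities $1-\exp(-2n^{2-d}(\phi_x\phi_y)^+)$.

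A \emph{cluster} $C$ is a component of vertices for the open edges. Its \emph{metric cluster} is the closure of the corresponding component of $\{\phi\ne0\}$. It has a sign $\sigma_C$ and a measure $\nu_C=n^{-d}\sum_{x\in C}|\phi_x|\delta_x$. Thus $\phi(f):=\langle\phi,f\rangle=\sum_C\sigma_C\nu_C(f)$.

When $V=0$ on $D_n$ we write $\phi_n$ and $G_{D_n}$. This kernel satisfies the usual bounds near the diagonal, and $G_{D_n}f\to G_Df$ in $L^2$ for bounded continuous $f$. We use three facts from \cite{Lup16}.
\begin{enumerate}
\item[(M1)] Given $|\phi|$ and the clusters, the signs are i.i.d.\ and symmetric. Hence
\begin{equation}\label{e:two}
\E_V[|\phi_x\phi_y|\1_{x\lr y}]=G_V(x,y),\qquad \E_V\Big[\Big(\sum_C\nu_C(f)^2\Big)^p\Big]\le\E_V[\phi(f)^{2p}]\quad(p\ge1).
\end{equation}
\item[(M2)] The strong Markov property holds on the metric graph. In particular, reveal some metric clusters one at a time, with the field on them. The rest then has law $\P_{V'}$, where $V'=\infty$ on the revealed vertices, $V'\ge V$ at their neighbours, and $V'=V$ elsewhere. For a single cluster we write $V'=V_C$ and $T_C=G_V-G_{V_C}$.
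\item[(M3)] The pair formed by $|\phi|$ and the open edges is stochastically decreasing in $V$, by the loop soup representation. For $d\ge3$ it is dominated by the same pair on the whole lattice.
\end{enumerate}

\begin{thm}[Crossing probabilities]\label{t:cross}
Let $p_n(r,R)$ be the supremum over $x$ and $V$ of the probability that a cluster joins $B(x,r)$ to the complement of $B(x,R)$. If $d\in\{3,4,5\}$, then $p_n(r,R)\lesssim(r/R)^{d/2-1}$ for $1/n\le r\le R$. If $d=2$, then $\lim_{r\to0}\limsup_np_n(r,R)=0$ for every $R>0$.
\end{thm}

By (M3), the first statement follows from the same bound on $\Z^d$, which is \cite[Theorem 1.2]{CD24a}. The second follows from \cite[Theorem 3]{ALS} in a large square: there the clusters converge to a locally finite family, and a fixed point a.s.\ lies in none of its members.

Reveal the clusters meeting $B(x,r)$ one at a time. By (M2), the number of those that leave $B(x,R)$ is at least $m$ with probability at most $p_n(r,R)^m$. Covering by small balls gives the following, for $2\le d\le 5$, uniformly in $V$ and in large $n$.
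\begin{enumerate}
\item[(M4)] The number $N_\eps$ of clusters of diameter at least $\eps$ has bounded moments of all orders. The expected number of those that meet $B(x,\delta)$ has $\limsup_n$ tending to $0$ with $\delta$, uniformly in $x$. If $d\ge3$, the expected number of clusters joining $B(x,r)$ to the complement of $B(x,3r/2)$ is bounded uniformly in $r\geq 1/n$.
\end{enumerate}

\section{Existence of the excursion decomposition and its properties}\label{s:exist}

Compactness gives limiting measures easily. The work lies in the Markov property: the limiting clusters must act as a Dirichlet boundary at all their points, and they must be the supports of their measures. We start with two lemmas that deal with these points.

\subsection{Mass and capacity}

\begin{lemma}\label{l:mass}
Let $A$ be a local set and $U$ an open cube with $\overline U\subset D$. Suppose that $\Phi_A$ is a.s.\ a finite signed measure in $U$. Then $A\cap U$ is a.s.\ polar on the event $\{\Phi_A|_U=0\}$. If $d\ge6$, it is a.s.\ polar.
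\end{lemma}

\begin{proof}
Let $Q_i$ be the closed cubes of a grid of side $r$ whose doubles lie in $U$. Split them into $2^d$ families, in each of which the doubles have disjoint interiors. Let $v_i$ be a rescaled copy of a fixed bump function, supported in the double of $Q_i$, constant on $Q_i$, and with $\|\nabla v_i\|_2=1$. Then $v_i\asymp r^{1-d/2}$ on $Q_i$, and $|\Delta v_i|\lesssim r^{-1-d/2}$.

In each family the variables $\xi_i=(\Phi,-\Delta v_i)$ are i.i.d.\ standard Gaussians. Write $\xi_i=X_i+\xi_i'$ with $X_i=(\Phi_A,-\Delta v_i)$. Given $\F$, the vector $(\xi_i')$ is centred Gaussian, and $\xi_i'$ has variance $1-t_i$, where $t_i=\|\nabla(v_i-P_{D\setminus A}v_i)\|_2^2$. The function $v_i-P_{D\setminus A}v_i$ equals $v_i$ q.e.\ on $A$. Hence
\[
t_i\gtrsim r^{2-d}\capa(A\cap Q_i),\qquad \sum_i|X_i|\lesssim r^{-1-d/2}|\Phi_A|(U),
\]
where $\capa$ is the capacity relative to $D$.

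\v Sid\'ak's inequality \cite{Sid} says that a centred Gaussian vector satisfies $\P(|\xi_i'|\le s_i\ \forall i)\ge\prod_i\P(|\xi'_i|\le s_i)$. Integrating against $\prod_i e^{-s_i}ds_i$, we get within a family
\[
\E\big[e^{-\sum|\xi_i|}\,\big|\,\F\big]\ge e^{-\sum|X_i|}\prod_i\E\big[e^{-|\xi_i'|}\,\big|\,\F\big]\ge e^{c\sum t_i-\sum|X_i|}\,\E\big[e^{-\sum|\xi_i|}\big]
\]
for a universal $c>0$. Therefore $\E\exp(c\sum t_i-\sum|X_i|)\le1$. Adding up the families gives
\begin{equation}\label{e:masscap}
\Sigma_r:=\sum_i\capa(A\cap Q_i)\lesssim r^{d/2-3}|\Phi_A|(U)+r^{d-2}Z_r,
\end{equation}
where $(Z_r)_r$ is a tight family.

If $A\cap U$ is not polar, it carries a compactly supported probability measure $\mu$ of finite energy $I(\mu)=\iint G_D\,d\mu\,d\mu$. We have $\mu(Q_i)^2\le\capa(A\cap Q_i)I(\mu|_{Q_i})$. For small $r$, Cauchy--Schwarz then gives $1\le\Sigma_r\sum_iI(\mu|_{Q_i})$. The last sum tends to $0$ by dominated convergence, so $\Sigma_r\to\infty$. In both cases of the statement the right side of \eqref{e:masscap} is tight, so this has probability zero.
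\end{proof}

\subsection{Clusters are thick at all their points}

\begin{lemma}\label{l:thick}
Let $2\le d\le5$, let $F\subset D$ be compact and let $\eps>0$. There is $\delta>0$ such that, for all large $n$, the following holds with probability at least $1-\eps$. For every cluster $C$ of $\phi_n$ of diameter at least $\eps$ and every $y\in C\cap F$, Brownian motion on the metric graph, started at any vertex of $B(y,\delta)$, hits the metric cluster before leaving $B(y,\eps)$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
For $d=2$ this is the discrete Beurling estimate, so let $d\ge3$. By covering, we may assume that $F=\overline B(z,a)$, with $B(z,4a)\subset D$ and $10a<\eps$.

Reveal one at a time the clusters of the vertices outside $B(z,4a)$. Consider one of them, say a positive one. Condition on the previous ones, and set the field to zero on them. To \emph{explore up to a ball $S$} means to follow the metric cluster from its starting vertex, stopping at the vertices of $S$. After this, the remaining field is $\phi^0+u$. Here $\phi^0$ has law $\P_V$ for some $V$, and $u\ge0$ is the harmonic extension of the values at the vertices where we stopped. Inside $S$, away from its boundary, $(L+V)u=0$, so $u$ is subharmonic.

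\emph{Step 1: a hitting estimate.} Let $S=B(x,r)$, and let $\rho$ be the exit distribution from $B(x,r/2)$ of simple random walk started at $x$. We claim that, given the exploration up to $S$,
\begin{equation}\label{e:hit}
\P\big(\text{the cluster meets }B(x,r/8)\big)\le c_0\,r^{d/2-1}u(\rho),
\end{equation}
where $c_0$ depends only on $d$.

For a field $\psi$ on the unexplored graph, let $H(\psi)$ be the number of its positive clusters that meet $B(x,r/8)$, minus the number of negative ones. For $\psi=\phi^0+u$, the clusters attached to the explored set are positive, and by (M2) the others have symmetric signs. So the probability in \eqref{e:hit} is at most $\E H(\phi^0+u)$.

Let $0\le\chi\le1$ equal $1$ on $B(x,r/4)$ and $0$ off $B(x,r/3)$, with $|\nabla\chi|\lesssim1/r$. Lowering a field without changing it in $B(x,r/8)$ splits positive clusters and merges negative ones. Thus $H(\phi^0+u)\le H(\phi^0+\chi u)$. By the Cameron--Martin formula,
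\[
\E H(\phi^0+\chi u)=\E[H(\phi^0)M],\qquad M=\exp\big(\phi^0(q)-\tfrac12\En_V(\chi u)\big),\quad q=(L+V)(\chi u).
\]
The function $q$ vanishes in $B(x,r/5)$. By (M1), only clusters that meet both $B(x,r/8)$ and $\supp q$ contribute, and we may replace $M$ by $M-1$. By Cauchy--Schwarz and (M4), the expectation is $\lesssim(e^{\En_V(\chi u)}-1)^{1/2}$. As probabilities are at most $1$, the left side of \eqref{e:hit} is $\lesssim\En_V(\chi u)^{1/2}$. Finally $\En_V(\chi u)\lesssim r^{d-2}u(\rho)^2$, by \eqref{e:cacc} and Harnack's inequality for the harmonic majorant of $u$ in $B(x,r/2)$.

\emph{Step 2: many consecutive thin scales are unlikely.} First explore up to $B(z,3a)$, and call the result $(\F_0,u_0)$. By (M4), the expected number of clusters that reach this ball is bounded. In its interior, $u_0$ is the conditional mean density of $\nu_C$. By subharmonicity, the expected sum over clusters of $\sup_{B(z,2a)}u_0$ is therefore $\lesssim\E\sum_{\diam C\ge a}\nu_C(1)$. This is bounded, by \eqref{e:two}, (M4) and Cauchy--Schwarz. Put $r_j=8^{-j}$. For $k_0$ large, with high probability all clusters satisfy
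\begin{equation}\label{e:init}
\sup_{B(z,2a)}u_0\le r_{k_0}^{1-d/2}.
\end{equation}

Fix $k\ge k_0$ and a vertex $x\in B(z,3a/2)$. Explore successively up to $B(x,r_j)$, for $j=k,\dots,2k$. Denote by $\F_j$, $u_j$, $\rho_j$ the corresponding objects; when $j=k$, the index $j-1$ refers to stage $0$. Set
\[
Y_j=r_j^{d/2-1}u_j(\rho_j),\qquad \xi_j=r_j^{d/2-1}(u_j-u_{j-1})(\rho_j).
\]
Let $t_j$ be $r_j^{d-2}$ times the decrease, during stage $j$, of the conditional variance of $\sum_w\rho_j(w)\phi_w$. Comparing the conditional Laplace transforms of this variable given $\F_{j-1}$ and $\F_j$ gives
\[
\E[e^{\lambda\xi_j-\lambda^2t_j/2}\mid\F_{j-1}]=1 .
\]
Call $j$ \emph{thin} if $t_j\le\eta$. With $\lambda=\eta^{-1/2}$ we get $\E[e^{\xi_j^+/\sqrt\eta}\1_{j\text{ thin}}\mid\F_{j-1}]\le3$.

By subharmonicity, $Y_j\le Y_{j-1}/2+\xi_j^+$ for $j>k$. Under \eqref{e:init} we also have $Y_k\le1+\xi_k^+$. Hence $\sum Y_j\le2+2\sum\xi_j^+$, where the sums are over $k\le j<2k$.

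Suppose that all these $j$ are thin and that the cluster meets $B(x,r_{2k})$. Let $\theta>0$ and take $k_0\ge1/\theta$. Either $\sum\xi_j^+>\theta k$, or at least $k/2$ of the indices satisfy $Y_j\le8\theta$. By \eqref{e:hit}, the probability of our supposition given $\F_0$ is thus at most
\[
3^ke^{-\theta k/\sqrt\eta}+2^k(8c_0\theta)^{k/2}.
\]
Choose $\theta$, and then $\eta$, so that this is at most $2\cdot8^{-3dk}$. Take a union bound over $x$ in an $(r_{2k}/2)$-net, which has $O(8^{2dk})$ points, and over any fixed finite set of $k\ge k_0$. With probability tending to $1$ as $k_0\to\infty$, uniformly in the finite set, for each of these $k$ and each $y\in C\cap F$ there is a net point $x$ within $r_{2k}/2$ of $y$ that has a non-thin index $j\in[k,2k)$.

\emph{Step 3: conclusion.} Let $X$ be Brownian motion on the whole metric lattice, and let $\tau$ be its hitting time of the set explored at stage $j$. This set lies outside $B(x,0.9r_j)$. The hitting formula for the difference of two Green's functions gives
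\[
\eta<t_j\lesssim r_j^{d-2}\,E_x\big[|X_\tau-x|^{2-d};\tau<\infty\big].
\]
The Green's function is superharmonic, so the paths that leave $B(x,Rr_j)$ before $\tau$ contribute $O(R^{2-d})$ to the right side. For a suitable $R=R(\eta)$, the motion therefore hits the cluster before leaving $B(x,Rr_j)$ with probability at least $c\eta$. By Harnack's inequality this holds from any vertex of $B(x,r_j/4)$, with another $c$.

So, if $k_0$ is large, from any vertex of $B(y,r_{2k})$ the motion hits the cluster before leaving $B(y,r_{k/2}/2)$ with probability at least $c\eta$. Use this for $k=4^ik_0$, $1\le i\le m$. From $B(y,r_{2\cdot4^mk_0})$, the motion leaves $B(y,\eps)$ without hitting the cluster with probability at most $(1-c\eta)^m$.
\end{proof}

\subsection{Construction}

\begin{proof}[Proof of existence in Theorems \ref{t:main} and \ref{t:conv}, and proof of Theorem \ref{t:prop}]
\leavevmode

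\emph{Step 1: the limit.} Order the clusters of $\phi_n$ by decreasing diameter, breaking ties without using the signs, and denote them by $(C^n_k,\sigma_k^n,\nu_k^n)$. We use $H^{-d}(\R^d)$ for the field, the Hausdorff topology for sets, and the weak topology for measures. Everything is tight by \eqref{e:two}. By Skorokhod's theorem we may assume that, along a subsequence, a.s.
\[
\big(\phi_n,(C_k^n,\sigma_k^n,\nu_k^n)_k\big)\to\big(\Phi,(\Gamma_k,\sigma_k,\nu_k)_k\big).
\]
The sets $\Gamma_k$ are connected, and $\diam\Gamma_k\to0$ by (M4). The signs are i.i.d.\ and independent of $(\Gamma_k,\nu_k)_k$. By \eqref{e:two},
\[
\E\sum_{\diam C<\eps}\nu_C(1)^2\le n^{-2d}\sum_{|x-y|<\eps}G_{D_n}(x,y),
\]
which is small with $\eps$, uniformly in large $n$. Together with (M4) and the moment bound in \eqref{e:two}, this shows that $\E\sum_{k>m}\nu_k^n(1)^2$ is small for large $m$, uniformly in large $n$. Hence $(\Phi,f)=\sum_k\sigma_k\nu_k(f)$ in $L^2$, and
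\[
\E\sum_k\nu_k(dx)\nu_k(dy)=G_D(x,y)\,dx\,dy.
\]
In particular the $\nu_k$ have no atoms, and a.s.\ they do not charge $\partial D$ or any given Lebesgue-null set. Put $C_k=\supp\nu_k\subseteq\Gamma_k$.

\emph{Step 2: $\nu_j(\Gamma_k)=0$ for $j\ne k$.} Let $C^\delta$ be the $\delta$-neighbourhood of $C$. Conditioning on $C$ and using (M2) and \eqref{e:two},
\[
\E\sum_{\diam C\ge\eps}\ \sum_{C'\ne C}\nu_{C'}(C^\delta)^2\lesssim\E\sum_{\diam C\ge\eps}\langle\1_{C^\delta},\1_{D_n}\rangle .
\]
By (M4), the right side tends to $0$ as $n\to\infty$ and then $\delta\to0$. The claim follows from Fatou's lemma. The same estimate shows that each $\Gamma_k$ is Lebesgue-null.

\emph{Step 3: Green's functions.} Call $K\subset D$ \emph{admissible} if it is the closed $\ell^\infty$-neighbourhood of radius $\delta>0$ of a compact set $K'$, where $\delta$ is not an atom of the law of any $\dist_\infty(\Gamma_k,K')$. Let $A_n$ be the union of the clusters that meet $K$. Then
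\[
A_n\to A:=K\cup\bigcup_{\Gamma_k\cap K\ne\emptyset}\Gamma_k,\qquad \phi_n\1_{A_n}\to\Phi_K:=\sum_{\Gamma_k\cap K\ne\emptyset}\sigma_k\nu_k .
\]
Let $V_n$ be the killing left by (M2). We claim that for bounded continuous $f$,
\begin{equation}\label{e:green}
G_{V_n}f\to G_{D\setminus A}f\quad\text{in $L^2$, in probability.}
\end{equation}

The interpolations of $G_{V_n}f$ are bounded in $H_0^1(D)$, hence tight in $L^2$. Let $g$ be a limit, taken jointly with all the other variables. Then $g\in H^1_0(D)$ and $-\Delta g=f$ in $D\setminus A$. Moreover $g=0$ a.e.\ on $K$, and hence q.e.\ on $K$, since $K$ is a union of cubes of fixed size.

Every point $y\in(A\cap D)\setminus K$ belongs to a $\Gamma_k$ of positive diameter. On the event of Lemma \ref{l:thick}, the Markov property of Brownian motion gives $|G_{V_n}f|\lesssim\eps$ within distance $\delta$ of $C\cap F$, for all clusters $C\subseteq A_n$ of diameter at least $\eps$. So a.s., for all such $y$,
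\begin{equation}\label{e:reg}
\lim_{\delta\to0}\operatorname*{ess\,sup}_{B(y,\delta)}|g|=0 .
\end{equation}
Thus $g=0$ q.e.\ on $A$. It follows that $g\in H^1_0(D\setminus A)$, which proves \eqref{e:green}. The same proof applies to $A_n=C_k^n$ and $A=\Gamma_k$, on the event $\diam\Gamma_k>0$.

Let $H$ be a bounded continuous function of the excursions that meet $K$. By (M2),
\[
\E\big[He^{i(\phi_n-\phi_n\1_{A_n})(f)}\big]=\E\big[He^{-\langle f,G_{V_n}f\rangle/2}\big].
\]
Passing to the limit shows that $A$ is a local set with $\Phi_A=\Phi_K$.

\emph{Step 4: supports.} Let $U$ be an open cube with $\overline U\subset D\setminus K$. If no $\nu_k$ with $\Gamma_k\cap K\ne\emptyset$ charges $U$, then $A\cap U$ is polar by Lemma \ref{l:mass}. In that case $G_{D\setminus A}1$ extends to a strictly positive solution of $-\Delta g=1$ in $U$, and \eqref{e:reg} forces $A\cap U=\emptyset$. Therefore
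\begin{equation}\label{e:supp}
A\cap D\subseteq K\cup\bigcup_{\Gamma_k\cap K\ne\emptyset}C_k .
\end{equation}
If $\nu_k\neq0$, Step 2 provides a point of $C_k\cap D$ that lies in no other $\Gamma_j$. Apply \eqref{e:supp} to cubes, from a countable admissible family, that shrink to this point. This gives $\Gamma_k\cap D=C_k\cap D$. We now discard the indices with $\nu_k=0$. By \eqref{e:supp}, condition (2) of Definition \ref{d:exc} holds for admissible $K$.

Next we show that $C_k$ is connected. Suppose that it is the disjoint union of two non-empty compact sets $F_1$ and $F_2$, and let $W$ be open with $\overline W\subset D$. Since $\Gamma_k\cap\overline W\subseteq C_k$, for large $n$ no path of $C_k^n$ inside $W$ joins small neighbourhoods of $F_1$ and $F_2$. Hence
\[
\nu_k(F_1)\nu_k(F_2)\le\liminf_n\ n^{-2d}\sum_{x,y}|\phi_x\phi_y|\1\{x\lr y,\text{ but not inside }W\}.
\]
By \eqref{e:two} and (M3), the expectation of the right side is at most $\iint(G_D-G_W)$. This tends to $0$ as $W\uparrow D$, so such a splitting has probability zero.

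\emph{Step 5: general $K$.} For compact $K\subset D$, take admissible neighbourhoods $K_i\downarrow K$. By local finiteness, $K_i^{exc}\downarrow K^{exc}$. Thus $G_{D\setminus K_i^{exc}}\uparrow G_{D\setminus K^{exc}}$, and $\Phi_{K_i}\to\Phi_K$ in $L^2$, so (2) passes to the limit. For relatively closed $K$, take compact sets $K_i\uparrow K$. Then $\bigcup_iK_i^{exc}=K^{exc}$, so the spaces $H^1_0(D\setminus K_i^{exc})$ decrease to $H_0^1(D\setminus K^{exc})$. Again (2) passes to the limit.

\emph{Step 6: convergence of the sums.} Let $\mathbb X$ be a separable Banach space, continuously embedded in the distributions, that a.s.\ contains $\Phi$. By Fernique's theorem, $\E\|\Phi\|_{\mathbb X}<\infty$. Each partial sum is the conditional expectation of $\Phi$ given the unsigned excursions and the signs appearing in that sum. The martingale convergence theorem in $\mathbb X$ gives a.s.\ convergence. Finally, $\Phi$ belongs to $H^s(\R^d)$ exactly when $s<1-d/2$.
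\end{proof}

\section{Uniqueness in dimension two}\label{s:uniq}

In this section $d=2$, and $(C_k,\sigma_k,\nu_k)_k$ is a decomposition constructed above. We compare it with a second collection $(\hat C_j,\hat\sigma_j,\hat\nu_j)_j$, coupled so that the two are conditionally independent given $\Phi$.

\begin{prop}\label{p:uniq}
Suppose that the second collection satisfies condition (3) of Definition \ref{d:exc}, and that one of the following holds.
\begin{enumerate}[(a)]
\item It satisfies (2) whenever $K$ is a closed dyadic square in $D$.
\item Its clusters are pairwise disjoint, and it satisfies (2) whenever $K$ is a horizontal or vertical segment in $D$ issued from $\partial D$.
\end{enumerate}
Then the two collections are a.s.\ equal.
\end{prop}

For $K$ as in (a) or (b), let $A=A_K$ be the closure of the set $K^{exc}$ of the second collection. Let $\F$ be generated by the excursions of that collection that meet $K$. Then $A$ is a compact connected local set with zero boundary values. The proposition rests on two lemmas.

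\begin{lemma}\label{l:dich}
Almost surely, each $C_k$ is either contained in $A$ or disjoint from $A$.
\end{lemma}

\begin{lemma}\label{l:flip}
Condition on $\F$, on $(C_k,\nu_k)_k$, and on the signs of the $C_k$ contained in $A$. Then the other signs are i.i.d.\ and symmetric. Moreover $\Phi_A=\sum_{C_k\subseteq A}\sigma_k\nu_k$. If $C_k\subseteq A$, then off $\overline K$ the restriction of the measure $\Phi_A$ to $C_k$ is $\sigma_k\nu_k$.
\end{lemma}

\subsection{Proofs of the lemmas}
Both proofs use the following observation. Let $b$ be a deterministic closed set and $W=D\setminus b$. Let $Y$ be bounded and $\F$-measurable, and suppose that it vanishes unless $A\subseteq b$. On $\{A\subseteq b\}$, the field $P_W\Phi=P_W\Phi^A$ is independent of $\F$ and of $\Phi-P_W\Phi$. By conditional independence,
\begin{equation}\label{e:local}
\E[Y\mid\Phi,(C_k,\sigma_k,\nu_k)_k]\ \text{ is a function of }\Phi-P_W\Phi .
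\end{equation}
For dyadic $\delta$, let $A^\delta$ be the union of the closed dyadic squares of side $\delta$ that are within distance $\delta$ of $A$. This set is connected and takes finitely many values.

\begin{proof}[Proof of Lemma \ref{l:dich}]
We begin with a lattice estimate. Let $C_x$ be the cluster of $x$. Let $\operatorname{Cap}(C)$ be the effective conductance between $C$ and the cemetery, so that $\operatorname{Cap}(C)\le\langle\kappa,T_C\kappa\rangle$. Since $G_V\kappa=1$, the Cameron--Martin formula and (M2) give, for $\lambda>0$,
\[
\E_V[(\phi_x-\lambda)^+]=\E_V\Big[\phi_x^+\exp\Big(-\lambda\nu_{C_x}(\kappa)-\frac{\lambda^2}2\langle\kappa,T_{C_x}\kappa\rangle\Big)\Big].
\]
The left side is at least $\E_V[\phi_x^+]-\lambda$. Taking $\lambda=t^{-1/2}$, we obtain
\begin{equation}\label{e:captail}
\E_V\big[|\phi_x|\1\{\operatorname{Cap}(C_x)\ge t\}\big]\le6t^{-1/2}.
\end{equation}

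Fix dyadic numbers $\delta'\ll\delta\ll\eps<\diam K$. It is enough to show that
\[
Z=\sum_k\nu_k(D\setminus A^\eps)\1\{C_k\cap A\ne\emptyset\}
\]
vanishes. Fix a possible value $(b_1,b_2,b_3)$ of $(A^\eps,A^\delta,A^{\delta'})$, let $Y$ be its indicator, and put $W=D\setminus b_3$. Set
\[
Z'=\sum_k\nu_k(D\setminus b_1)\1\{C_k\text{ meets the interior of }b_2\},\qquad Z_n=n^{-2}\sum_{x\notin b_1}|\phi_x|\1\{x\lr b_2\}.
\]
Then $Z\le Z'$ when $Y=1$, and $Z'\le\liminf_n Z_n(\phi_n)$.

Write $\phi_n=\phi_n^0+h_n$, where $\phi_n^0$ is the GFF in $D_n\setminus b_3$ and $h_n$ is independent of it. Consider a cluster of $\phi_n^0$ that contains a vertex outside $b_1$ and a vertex $y\in b_2$. Every square contour around $y$ of radius between $4\delta$ and $\eps/4$ meets both this cluster and $b_3$. These contours are disjoint, so the cluster has $\operatorname{Cap}\gtrsim\log(\eps/\delta)$. By \eqref{e:captail}, $\E Z_n(\phi_n^0)\lesssim\log(\eps/\delta)^{-1/2}$.

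Let $\chi$ be a cutoff that equals $1$ near the closure of $b_2^c$ and vanishes within distance $\delta/4$ of $b_3$, with $|\nabla\chi|\lesssim1/\delta$. Let $S$ be a compact neighbourhood of $\supp\nabla\chi$ at distance at least $\delta/8$ from $b_3$. Then $Z_n(\phi_n)=Z_n(\phi_n^0+\chi h_n)$. The Cameron--Martin bound on total variation and \eqref{e:cacc} give
\[
\E[Z_n(\phi_n)\wedge1\mid h_n]\lesssim\log(\eps/\delta)^{-1/2}+\delta^{-1}\|h_n\|_{L^2(S)} .
\]

The pair $(\phi_n,h_n)$ converges in law to $(\Phi,h)$, where $h=\Phi-P_W\Phi$. As $h$ is a function of $\Phi$, this holds jointly with the clusters. Near $S$ the variance of $h_n(x)$ is bounded in terms of $\delta$. By \eqref{e:cacc} and Rellich's theorem, the convergence of $h_n$ thus holds in $L^2(S)$ as well. The last bound therefore holds for $\E[Z'\wedge1\mid h]$, and by \eqref{e:local},
\[
\E[Y(Z\wedge1)]\lesssim\E\big[Y\big(\log(\eps/\delta)^{-1/2}+\delta^{-1}\|h\|_{L^2(S)}\big)\big].
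\]
Given $\F$, on $\{Y=1\}$, the variable $h(x)$ is centred with variance $(G_{D\setminus A}-G_{D\setminus A^{\delta'}})(x,x)$. At distance at least $\delta/8$ from $A^{\delta'}$, this is bounded in terms of $\delta$, and it decreases to $0$ with $\delta'$. Sum over $(b_1,b_2,b_3)$, let $\delta'\to0$, and then let $\delta\to0$. We get $Z=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:flip}]
The field $\Phi-P_{D\setminus b}\Phi$ is determined by the restriction of $\Phi$ to any neighbourhood of $b$. So on $\{C_k\cap b=\emptyset\}$, the function in \eqref{e:local} is unchanged when $\sigma_k$ is flipped. Hence, on $\{A^\delta=b,\ C_k\cap b=\emptyset\}$, the sign $\sigma_k$ is symmetric given $\F$, the unsigned excursions, and all other signs. These events cover $\{C_k\cap A=\emptyset\}$, which proves the first claim.

Since $\E\sum_k\|\nu_k\|_{H^{-1}}^2<\infty$, the sum $S=\sum_{C_k\cap A=\emptyset}\sigma_k\nu_k$ converges a.s.\ in $H^{-1}$. By Lemma \ref{l:dich}, $S=\Phi=\Phi^A$ off $A$. With $\chi_m$ as in \eqref{e:cutoff}, we thus have $(S-\Phi^A,f)=(S-\Phi^A,f\chi_m)$. The conditional variance of $(S,f\chi_m)$ is $\sum_{C_k\cap A=\emptyset}\nu_k(f\chi_m)^2$, which tends to $0$. Together with \eqref{e:cutoff}, this gives $S=\Phi^A$.

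Now let the cutoffs $\chi_m$ decrease to $\1_{C_k}$, and let $f$ be supported off $\overline K$. By condition (3), $\sum_{l\ne k}\nu_l(f\chi_m)^2\to0$. Hence, in probability, $(\Phi,f\chi_m)\to\sigma_k\nu_k(f)$, and $(S,f\chi_m)\to0$ on $\{C_k\subseteq A\}$. As $\Phi_A=\Phi-S$ is a signed measure off $\overline K$, the last claim follows.
\end{proof}

\subsection{Conclusion of the uniqueness}

\begin{proof}[Proof of Proposition \ref{p:uniq}]
We first show that each $C_k$ meets exactly one cluster $\hat C_{j(k)}$, that it is contained in it, and that $\hat\sigma_{j(k)}=\sigma_k$. We then show that $k\mapsto j(k)$ is injective.

\emph{Case (a).} If squares $Q$ shrink to $z\in D$, local finiteness gives
\[
A_Q\downarrow\{z\}\cup\bigcup_{\hat C_j\ni z}\hat C_j.
\]
Take $z\in\hat C_j$ that lies in no other cluster of the second collection. Lemma \ref{l:dich} shows that each $C_k$ that meets $\hat C_j$ is contained in it. Taking instead $z\in C_k$ shows that $C_k$ meets some $\hat C_j$. If it met two, condition (3) would give $\hat\nu_j(C_k)=0$ for all $j$, contradicting the last claim of Lemma \ref{l:flip}. That claim also shows that the signs agree.

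Let $k\ne l$ and $w(Q)=\nu_k(Q)/\nu_k(D)$. The variable $\sigma_k\sigma_lw(Q)$ has mean zero. By Lemma \ref{l:flip}, so does its restriction to $\{C_l\cap A_Q=\emptyset\}$. Hence
\[
\E\big[\sigma_k\sigma_l\,w(Q)\1\{C_l\subseteq A_Q\}\big]=0 .
\]
Sum over the dyadic squares of one generation contained in $D$, and let their size tend to $0$. We get $\E[\sigma_k\sigma_l\1\{j(k)=j(l)\}]=0$. On this event $\sigma_k\sigma_l=1$, so it has probability zero.

\emph{Case (b).} We use the countably many segments of rational length on lines with a rational coordinate. Each $C_k$ meets two of them that lie on distinct parallel lines, and it is contained in $A_K$ for both. Off $\overline K$, the set $A_K$ is locally a finite union of disjoint clusters. So every point of $C_k$ has a relative neighbourhood contained in a single $\hat C_j$. By connectedness, $C_k$ lies in a single cluster. Its sign is given by Lemma \ref{l:flip}.

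Fix a segment $K$, and an increasing finite sequence $K_1,\dots,K_m=K$ of initial pieces. Let $i(k)$ be the first $i$ with $C_k\subseteq A_{K_i}$, or $\infty$ if there is none. This is also the first $i$ for which $K_i$ meets $\hat C_{j(k)}$. By Lemma \ref{l:flip}, for $k\neq l$ the product $\sigma_k\sigma_l$ has mean zero on each of the events $\{i(k)<i(l)\}$, $\{i(l)<i(k)\}$ and $\{i(k)=i(l)=\infty\}$. So it has mean zero on $\{i(k)=i(l)<\infty\}$. As the subdivision is refined, this event decreases, by disjointness, to $\{j(k)=j(l),\ \hat C_{j(k)}\cap K\ne\emptyset\}$. As before, this has probability zero.

\emph{End of the proof.} By Lemma \ref{l:flip} and injectivity, off $\overline K$ we have an identity between locally finite sums:
\[
\sum_{j:\,\hat C_j\cap K\ne\emptyset}\hat\sigma_j\hat\nu_j=\sum_{k:\,\hat C_{j(k)}\cap K\ne\emptyset}\sigma_k\nu_k .
\]
Restrict it to a given $\hat C_j$, for two choices of $K$ that meet $\hat C_j$ and have disjoint closures. We find that $j=j(k)$ for some $k$, and that $\hat\sigma_j\hat\nu_j=\sigma_k\nu_k$.
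\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
Proposition \ref{p:uniq}, applied to a conditionally independent copy, shows that our decomposition is a function of $\Phi$. Any other decomposition then equals this function. In case (a) we saw that each $C_k$ meets only one cluster of the second collection, so the clusters are pairwise disjoint.
\end{proof}

\section{Non-uniqueness in dimensions three, four and five}\label{s:nonuniq}

Let $d\in\{3,4,5\}$. When the field is raised, macroscopic positive clusters merge through single edges. We show that, even when all values at the vertices are known, these mergers occur at a uniformly integrable rate. Their times therefore cannot be predicted from the field.

\subsection{The contact between a cluster and the boundary}
For $g\ge0$, write $\N_g[F]=\E_V\sum_C\nu_C(g)F(C)$, where $F$ may depend on the metric cluster and on the field on it. For all functions $a$ and $b$,
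\begin{equation}\label{e:three}
\N_g[\nu_C(a)\nu_C(b)]=\N_g[\langle a,T_Cb\rangle]+\sqrt{\frac2\pi}\;n^{-d}\sum_xg(x)\frac{G_Va(x)\,G_Vb(x)}{\sqrt{G_V(x,x)}} .
\end{equation}
To see this, compute $\operatorname{Cov}(|\phi_x|,\phi(a)\phi(b))$ once by conditioning on the metric cluster of $x$, and once by Gaussian integration by parts.

\begin{prop}\label{p:contact}
Fix $\eps>0$ and a bounded $g\ge0$. Suppose that $0\le\mu\le\min(\kappa,2dn^2)$ and that $\dist(\supp\mu,\supp g)\ge\eps$. Then $I:=\N_g[\nu_C(\mu)^2]$ is bounded uniformly in $V$, $\mu$ and large $n$.
\end{prop}

\begin{proof}
We have $G_V\mu\le1$. If $\mu(x)=0$, the equation for $G_V\mu$ at $x$ gives
\[
G_V\mu(x)\le\frac{2dn^2}{2dn^2+V(x)}\le2dn^{2-d}G_V(x,x).
\]
So the last term of \eqref{e:three} is bounded when $a=b=\mu$, and
\begin{equation}\label{e:I}
I\lesssim1+\N_g[\langle\mu,T_C\mu\rangle].
\end{equation}

\emph{Step 1: a deterministic inequality.} Let $\beta=9/4$ and $k_y(x)=(|x-y|+1/n)^{-\beta}$. We claim that, for every $C$,
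\begin{equation}\label{e:hardy}
\langle\mu,T_C\mu\rangle\lesssim1+n^{-d}\sum_y\mu(y)\,(T_Ck_y)(y).
\end{equation}
Let $X$ be the walk with generator $-L$, killed by $V$ at time $\zeta$. Mark its path at rate $V_C-V$, and let $\tau$ be the time of the first mark. Write $E_\mu=n^{-d}\sum_y\mu(y)E_y$. Then $\langle\mu,T_C\mu\rangle=E_\mu\int_0^\zeta\mu(X_t)\1_{\tau\le t}\,dt$. A marked path has a mark in one of its two halves, so reversibility gives
\[
\langle\mu,T_C\mu\rangle\le2E_\mu\int_0^\zeta\mu(X_t)\1_{2\tau\le t}\,dt .
\]
Put $s=2\tau\vee n^{-2}$. Before time $s$ we use $\mu\le2dn^2$. The conditional expectation of the integral after time $s$ is at most $\1_{s<\zeta}$, because $G_V\mu\le1$. Also $\int_{s/2}^sdt/(t+n^{-2})\ge1/4$. Hence
\[
\langle\mu,T_C\mu\rangle\lesssim E_\mu\int_0^\zeta\frac{\1_{\tau\le t}}{t+n^{-2}}\,dt .
\]

Call a time $t$ \emph{slow} if $|X_t-X_0|+1/n\le(t+n^{-2})^{1/\beta}$. At such times $(t+n^{-2})^{-1}\le k_{X_0}(X_t)$, which produces the sum in \eqref{e:hardy}.

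Consider the other times with $t+n^{-2}\in[r,2r]$, where $r\ge n^{-2}$. Reverse the path and use that $\mu\le\kappa$, the rate of death. Their contribution is then at most a constant times
\[
r^{-1}\sup_xP_x\Big(\sup_{t\le2r}|X_t-x|+1/n>r^{1/\beta}\Big)\lesssim r^{-1}\min\big(1,r^{p(1/2-1/\beta)}\big),
\]
for any fixed $p$, by the moment bounds for the walk. As $\beta>2$, for large $p$ the sum over dyadic $r$ is bounded. This proves \eqref{e:hardy}.

\emph{Step 2: closing the estimate.} Apply \eqref{e:three} with $a=n^d\1_{\{y\}}$ and $b=k_y$; its last term is non-negative. Using also (M1),
\[
\N_g[(T_Ck_y)(y)]\le\N_g[|\phi_y|\1_{y\in C}\,\nu_C(k_y)]=\E_V\Big[\phi(k_y)\sum_C\sigma_C\nu_C(g)|\phi_y|\1_{y\in C}\Big].
\]
Let $\Xi=\max_{y\in D_n}|\phi(k_y)|$. By \eqref{e:I}, \eqref{e:hardy} and Cauchy--Schwarz,
\[
I\lesssim1+\E_V\Big[\Xi\sum_C\nu_C(g)\nu_C(\mu)\Big]\le1+I^{1/2}\,\E_V\Big[\Xi^2\sum_{\diam C\ge\eps}\nu_C(g)\Big]^{1/2}.
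\]
The last sum has bounded moments by \eqref{e:two} and (M4). So does $\Xi$, for the following reason. The discrete Sobolev inequality gives $\operatorname{Var}\phi(v)\lesssim\|v\|_{L^q(D_n)}^2$, with $q=2d/(d+2)$. Since $d\ge3$, we have $(\beta+1/8)q<d$. Hence $\|k_y\|_q\lesssim1$ and $\|k_y-k_{y'}\|_q\lesssim|y-y'|^{1/8}$, and Kolmogorov's criterion applies. Thus $I\lesssim1+I^{1/2}$. As $I$ is finite, it is bounded.
\end{proof}

\subsection{Mergers cannot be predicted}

\begin{proof}[Proof of non-measurability in Theorem \ref{t:conv}, and of Theorem \ref{t:main}(2)]
We work along a subsequence as in Section \ref{s:exist}.

\emph{Step 1: test functions.} Any cluster $C_k$ is Lebesgue-null, and it is non-polar by \eqref{e:reg}. So Brownian motion from some ball in $D\setminus C_k$ has positive probability to exit $D\setminus C_k$ at a point of $D$. This exit distribution charges arbitrarily small balls, and $\nu_k$ has no atoms. By countability, there are deterministic $f,g,h\in C_c^\infty(D)$, with values in $[0,1]$ and pairwise disjoint supports, such that
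\begin{equation}\label{e:pos}
\E\sum_k\nu_k(f)\big(g,(G_D-G_{D\setminus C_k})(-\Delta h)\big)>0 .
\end{equation}
Here $(G_D-G_{D\setminus C_k})(-\Delta h)$ is the expected value of $h$ at the exit point. Let $2\eps$ be the least distance between the three supports.

\emph{Step 2: raising the field.} Put $\psi_t=\phi_n+th$ for $t\in[0,1]$. Take i.i.d.\ standard exponential variables $e_{xy}$, independent of the values $\phi_n$ at the vertices. Open the edge $xy$ as soon as $e_{xy}\le2n^{2-d}\psi_t(x)^+\psi_t(y)^+$. At time $0$ this gives the positive clusters of $\phi_n$. By the Cameron--Martin formula, the configuration at time $t$ has a density with respect to that at time $0$. This density is bounded in every $L^p$, uniformly in $n$ and $t$.

Summing over the positive clusters at time $t$, define
\[
Q_n(t)=\sum_C\nu_C(f)\nu_C(g).
\]
Since $h$ vanishes on the supports of $f$ and $g$, this is an increasing pure jump process. Consider the filtration generated by all values at the vertices and by the edges opened so far. In it, two positive clusters merge at rate
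\[
M(C,C')=2m(C,C')+2m(C',C),\qquad m(C,C')=n^{2-d}\sum_{x\in C,\ y\in C',\ x\sim y}h(x)\psi_t(y).
\]
The jump of $Q_n$ is then $w(C,C')+w(C',C)$, where $w(C,C')=\nu_C(f)\nu_{C'}(g)$. So $Q_n$ has compensator $\int Z_n(t)\,dt$, where $Z_n=\sum wM$, the sum being over ordered pairs of distinct positive clusters. Let $Z_n^\eta$ be the part of this sum where $w\le\eta$.

\emph{Step 3: upper bounds on the rate.} At time $0$, condition on the metric cluster $C$. Then $m(C,C')=\nu_{C'}(\mu)$, where
\[
\mu(y)=n^2\sum_{x\in C,\,x\sim y}h(x)\qquad(y\notin C).
\]
This function satisfies the hypothesis of Proposition \ref{p:contact} for the killing $V_C$. If $\nu_C(f)>0$, it vanishes unless $\diam C\ge\eps$. Hence
\[
\E\sum w(C,C')m(C,C')^2\lesssim\E\sum_{\diam C\ge\eps}\nu_C(f)\lesssim1 .
\]
Exchanging $f$ and $g$ bounds the term with $m(C',C)$. Thus $\E\sum wM^2\lesssim1$.

If $wM>0$, both clusters have diameter at least $\eps$. So $\sum w\1_{M>0}$ has bounded moments of all orders, and its part with $w\le\eta$ is at most $\eta N_\eps^2$. By Cauchy--Schwarz and H\"older, $\|Z_n(0)\|_{3/2}\lesssim1$ and $\|Z_n^\eta(0)\|_{3/2}\lesssim\sqrt\eta$. Using the density from Step 2, we obtain for all $t\in[0,1]$
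\begin{equation}\label{e:UI}
\|Z_n(t)\|_{4/3}\lesssim1,\qquad\|Z_n^\eta(t)\|_{4/3}\lesssim\sqrt\eta .
\end{equation}

\emph{Step 4: a lower bound.} By the Cameron--Martin formula, $t\mapsto\E Q_n(t)$ has a uniformly bounded second derivative. By (M1), its derivative at $0$ is
\[
\E[Q_n(0)\phi_n(Lh)]=\tfrac12\N_f[\nu_C(g)\nu_C(Lh)]=\tfrac12\N_f[\langle g,T_CLh\rangle].
\]
The second equality is \eqref{e:three}, whose last term is zero because $G_{D_n}Lh=h$ vanishes on $\supp f$. Now $T_CLh\ge0$, as it is the expected value of $h$ at the first mark. By \eqref{e:green} for single clusters, Fatou's lemma and \eqref{e:pos}, the derivative is bounded away from $0$ for large $n$.

So there are $t_0,c>0$ such that $\E\int_0^{t_0}Z_n\,dt\ge4c$. By \eqref{e:UI}, we can fix $\eta$ such that $\E\int_0^{t_0}(Z_n-Z_n^\eta)\,dt\ge2c$. Consequently the jumps $J$ of $Q_n$ in $[0,t_0]$ satisfy
\begin{equation}\label{e:jumps}
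\E\sum_J(J-\eta/2)^+\ge c .
\end{equation}

\emph{Step 5: contradiction.} Suppose that $Q=\sum_{\sigma_k=1}\nu_k(f)\nu_k(g)$ is a function of $\Phi$. Approximate this function in $L^1$ by bounded continuous ones. We have $(\phi_n,Q_n(0))\to(\Phi,Q)$ in law, and $Q_n(0)$ has bounded moments. It follows that $Q_n(0)-\E[Q_n(0)\mid\phi_n]\to0$ in $L^2$, where we condition on the values at the vertices. By the density bound, $Q_n(t)-\E[Q_n(t)\mid\phi_n]\to0$ in $L^1$ for each $t$.

Divide $[0,t_0]$ into $\ell$ equal intervals, and let $\Delta_i$ be the increments of $Q_n$. The function $x\mapsto(x-\eta/2)^+$ is superadditive. By \eqref{e:jumps}, Jensen's inequality and \eqref{e:UI}, as $n\to\infty$,
\begin{align*}
c\le\E\sum_i(\Delta_i-\eta/2)^+&\le o(1)+\E\sum_i\big(\E[\Delta_i\mid\phi_n]-\eta/2\big)^+\\
&\le o(1)+\E\int_0^{t_0}\Big(Z_n(t)-\frac{\ell\eta}{2t_0}\Big)^+dt\ \le\ o(1)+O(\ell^{-1/3}).
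\end{align*}
This is false for large $\ell$. So the decomposition is not a function of $\Phi$. Two conditionally independent copies of it are then two excursion decompositions of $\Phi$ that differ with positive probability.

\emph{Step 6: the sets.} Suppose that the family $\{\Gamma_k\}$, or the family $\{C_k\}$, were a function of $\Phi$. For every admissible cube $K$, the set $K^{exc}\cap D$ would be one too, and so would $\Phi_K$, by \eqref{e:cutoff}. Shrinking $K$ to a point $z$ recovers $\sum_{C_k\ni z}\sigma_k\nu_k$. By condition (3), the excursions are exactly the non-zero measures of this form with minimal absolute value, for the order on measures. They would be functions of $\Phi$, contrary to Step 5.
\end{proof}

Steps 3 and 4 also show that $Z_n(0)-Z_n^\eta(0)>0$ with probability bounded below, for small $\eta$. On this event two clusters of macroscopic mass are adjacent near $\supp h$. Hence two distinct limiting clusters intersect with positive probability.

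\section{Non-existence in high dimensions and further comments}\label{s:high}

\begin{proof}[Proof of Theorem \ref{t:main}(3)]
Suppose that a decomposition exists, and let $K\subset D$ be a closed cube. By local finiteness, $\Phi_K$ is locally a finite signed measure in $D\setminus K$. By Lemma \ref{l:mass}, the set $(K^{exc}\cap D)\setminus K$ is a.s.\ polar. So $\Phi-\Phi_K$ is a GFF in $D\setminus K$, independent of $\Phi_K$. Hence $\Phi_K$ is centred, with covariance $G_D-G_{D\setminus K}$.

For $v\in C_c^\infty(D\setminus K)$, the variable $(\Phi_K,\Delta v)$ therefore has variance zero. Thus $\Phi_K$ is a.s.\ harmonic in $D\setminus K$. It is also carried there by a Lebesgue-null set, so it vanishes in $D\setminus K$. This is impossible, because $G_D-G_{D\setminus K}$ is positive near $K$.
\end{proof}

This proof uses only local finiteness and the Markov property for one cube. Lemma \ref{l:mass} likewise shows that for $d\ge6$ there is no non-polar analogue of the first passage sets of \cite{FPS}.

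We have not proved uniqueness \emph{in law} for $d=3,4,5$. That is, we do not know whether all collections satisfying Definition \ref{d:exc} have the same joint law with $\Phi$. If they do, then Theorem \ref{t:conv} implies that no excursion decomposition in these dimensions is a function of the field.

\end{document}
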